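\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\QCMA}{\mathsf{QCMA}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\Ent}{\mathsf{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Quantum and Classical Proofs in Two-Way Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
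\maketitle

\begin{abstract}
In a \emph{Merlin--Arthur communication protocol}, two players check an
untrusted proof of a statement about their joint input. If they may exchange
qubits, the protocol is of type $\QMA$ when the proof is a quantum state, and
of type $\QCMA$ when it is a classical string. In 2014, Klauck and Podder
separated the two types for one-way communication, and asked for a separation
in the general two-way model.

We obtain an exponential separation. Deciding whether the difference of two
$O(N)\times N$ matrices has a small singular value has a one-way $\QMA$
protocol of cost $O(\log N)$. We prove that every $\QCMA$ protocol for this
promise problem costs $\Omega(N^{1/40})$, however many rounds and however much
prior entanglement it uses. Consequently, the Linear Subspace Distance problem
of Raz and Shpilka has polynomially large $\QCMA$ complexity.

The proof rests on a level-$d$ inequality for matrix-valued functions. This
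shows that even many runs of a protocol reveal very little about how the inputs
act on a hidden direction. Recovery maps from quantum information theory then
turn a rare set of accepted $1$-inputs into an accepted $0$-input.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a partial Boolean function of two inputs, held by Alice and Bob. In
a \emph{$\QMA$ protocol} for $f$, a prover who sees both inputs sends a quantum
state to Alice, and the players then exchange qubits. On each $1$-input some
proof must be accepted with probability at least $2/3$. On each $0$-input every
proof must be accepted with probability at most $1/3$. The \emph{cost} is the
length of the proof plus the number of qubits exchanged, and $\QMA(f)$ is the
least possible cost. In a \emph{$\QCMA$ protocol} the proof is a classical
string, which we give to both players. We write $\QCMA^*(f)$ for the least cost
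of such a protocol when the players may also share an arbitrary entangled state
that is independent of the inputs. This subsumes shared randomness.

Whether quantum proofs can be replaced by classical ones was asked by Aharonov
and Naveh \cite{AN} in 2002. In 2004, Raz and Shpilka \cite{RS} studied quantum
proofs in communication complexity. They found a complete problem, and showed
that $\QMA$ protocols can be exponentially cheaper than both quantum protocols
with no proof and classical protocols with a classical proof. Klauck and Podder
\cite{KP} then separated $\QMA$ from $\QCMA$ exponentially when Bob is not
allowed to speak. Their function becomes easy, even without a proof, once Bob
may send a short classical message. They posed the problem of separating the
two models for two-way communication \cite[Section 5]{KP}, and suggested the
complete problem as a candidate.

In this paper we solve their problem. Put $n=10^6N$. An \emph{input} is a
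$2n\times N$ matrix with entries in $N^{-2}\mathbb{Z}$ and operator norm at
most $2$, so that it is described by $O(N^2\log N)$ bits. For inputs $A$ and
$B$, define
\[
\SV_N(A,B)=
\begin{cases}
1 & \text{if } \min_{|v|=1}|(A-B)v|\le 1.05,\\
0 & \text{if } \min_{|v|=1}|(A-B)v|\ge 1.1.
\end{cases}
\]

\begin{theorem}\label{thm:main}
We have $\QMA(\SV_N)=O(\log N)$, by a one-way protocol without prior
entanglement, whereas $\QCMA^*(\SV_N)=\Omega(N^{1/40})$.
\end{theorem}

In particular, $\QCMA^{\mathrm{cc}}\ne\QMA^{\mathrm{cc}}$, where these are the
classes of partial functions with protocols of polylogarithmic cost. We have
not optimized the exponent, and we do not address total functions.

\subsection{Classical proofs, and rare events}

The usual first step in a lower bound for Merlin--Arthur protocols is to reduce
the error and then guess the proof. As Klauck \cite{Klauck} showed, this works
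for quantum proofs too. The resulting bounds therefore cannot tell the two
models apart.

For oracles, the difficulty has been overcome. Aaronson and Kuperberg \cite{AK}
separated $\QMA$ from $\QCMA$ with a unitary oracle that hides a random unit
vector. Bostanci, Haferkamp, Nirkhe and Zhandry \cite{BHNZ} found a classical
oracle, and further separations followed \cite{BHV,Cakan,Wang}. We borrow the
hidden vector from \cite{AK}. From \cite{BHNZ} we borrow the principle that a
classical proof, once guessed, pays for many runs of the verifier.

These two papers alter the oracle in places that the verifier is unlikely to
query. A communicating player, however, reads her whole input. Any change to it
may alter all her messages, and also which proof she accepts. So we need
another way of passing from accepted $1$-inputs to $0$-inputs. We prove the
following statement, in which $(A,B)$ is the \emph{planted pair} defined in
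Section~\ref{sec:prelim}. It is a $1$-input with probability $1-o(1)$.

\begin{theorem}\label{thm:rare}
Let $N$ be sufficiently large and let $c=\lceil N^{1/40}\rceil$. Let $p$ be the
acceptance probability of a protocol that uses a maximally entangled state and
$c$ alternating one-qubit messages. If $p\le 1/3$ on all $0$-inputs of $\SV_N$,
then
\[
\Pr[p(A,B)\ge 2/3]<2^{-c-1}.
\]
\end{theorem}

By contrast, guessing a quantum proof gives a cheap protocol that accepts every
$1$-input with probability $N^{-O(1)}$ and every $0$-input with far smaller
probability. Theorem~\ref{thm:rare} says that this success probability cannot
be gathered onto a comparable fraction of the inputs.

\subsection{Ideas and techniques}

In the planted pair, Alice has Gaussian matrices $X,G$ and Bob has Gaussian
matrices $Y,H$. A hidden unit vector $\psi$ satisfies $X\psi=Y\psi$, and the
answer depends on how strongly $x=G\psi$ and $y=H\psi$ are correlated. Our aim
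is to weaken this correlation without the protocol noticing.

\subsubsection*{Level-$d$ inequalities for matrix-valued functions}
Let $F$ be a matrix-valued function of a Gaussian matrix $\Gamma$, and let $v$
be a random direction. We show that $x\mapsto\E[F(\Gamma)\mid\Gamma v=x]$ is
very close, in trace norm, to a polynomial of low degree. A level-$d$
inequality limits the weight of $F$ on each level, and a random direction sees
only a small share of that weight. The inequality is a product-space form of
the matrix hypercontractivity of Ben-Aroya, Regev and de Wolf \cite{BRW}. The
conclusion is in the spirit of the sampling theorem of Klartag and Regev
\cite{KR}.

\subsubsection*{Analytic continuation}
If $X$ and $Y$ agreed on a large random subspace containing $\psi$, then $\psi$
would be a random direction in that subspace, and our sampling theorem would
show that Alice learns little about it. We vary the dimension of the subspace
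and extrapolate to dimension one, much as Razborov \cite{Razborov} varies the
size of an intersection. A second use of the sampling theorem then shows that
Bob learns little about $x$. The bound does not grow with the amount of
communication, up to a small power of $N$, and it survives conditioning on an
event of probability $e^{-O(c)}$.

\subsubsection*{Recovery maps}
Run many copies of the protocol on the same inputs. Since the total information
is bounded, one further copy adds almost none. Rotated Petz maps, as used by
Wilde \cite{Wilde} and by Junge, Renner, Sutter, Wilde and Winter \cite{JRSWW}
following Fawzi and Renner \cite{FR}, then let Alice resample $x$ consistently
with that copy. Bob does the same for $y$. We combine the two operations by the
cut-and-paste induction of Jain, Radhakrishnan and Sen \cite{JRS}. Either
operation alone preserves the planted distribution, but together they produce a
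$0$-input.

\subsection{Applications}

In the \emph{Linear Subspace Distance} problem $\mathrm{LSD}_d$ of \cite{RS},
each player holds a subspace of $\R^d$. They must decide whether the distance
between the unit spheres of the two subspaces is at most $0.1\sqrt2$ or at
least $0.9\sqrt2$. Its $\QMA$ complexity is $O(\log d)$. We confirm that the
candidate of Klauck and Podder is hard for classical proofs.

\begin{corollary}\label{cor:lsd}
We have $\QCMA^*(\mathrm{LSD}_d)=d^{\Omega(1)}$.
\end{corollary}

\section{Preliminaries: inputs and protocols}\label{sec:prelim}

Throughout, $N$ is sufficiently large, logarithms are natural, and $C$ denotes
absolute constants. A \emph{Gaussian matrix} has independent standard normal
entries. We write $\|\cdot\|$ for the norm of a vector or an operator, and
$\|\cdot\|_q$ for the norm of the Schatten class $S_q$. Powers and logarithms
of positive semidefinite operators are taken on their supports.

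\subsection{The planted pair and the resampled pair}

For real $n\times N$ matrices $X,G$, let $[X,G]$ be the matrix
$n^{-1/2}\binom{X}{G}$ with its entries rounded to $N^{-2}\mathbb{Z}$. If the
result has norm greater than $2$, replace it by zero.

Let $\psi$ be uniform on the unit sphere of $\R^N$. Given $\psi$, let $X,Y$ be
$n\times N$ Gaussian matrices that agree on $\psi$ and are independent on
$\psi^\perp$. Let $Z,Z_A,Z_B$ be further independent Gaussian matrices, and put
\[
G=(Z+Z_A)/\sqrt2,\qquad H=(Z+Z_B)/\sqrt2.
\]
The \emph{planted pair} is $A=[X,G]$, $B=[Y,H]$. Write $x=G\psi$, $y=H\psi$,
$z=Z\psi$ and $G^\perp=G-x\psi^T$, and define $H^\perp,Z^\perp$ likewise. Set
\[
\nu=(X,Y,\psi,Z^\perp).
\]
Note that $(x,y,z)$ is independent of $(\nu,G^\perp,H^\perp)$. Moreover $x,y$
are independent given $z$, and $G^\perp,H^\perp$ are independent given $\nu$.

Now let $\tilde z$ be a second sample from the law of $z$ given $(x,y)$. Let
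$x'$ be a fresh sample from the law of $x$ given $z$, and let $y'$ be a fresh
sample from the law of $y$ given $\tilde z$. Put $G'=x'\psi^T+G^\perp$ and
$H'=y'\psi^T+H^\perp$. The \emph{resampled pair} is $A'=[X,G']$, $B'=[Y,H']$.
The whole construction is symmetric under exchanging the players together with
$z$ and $\tilde z$.

\begin{lemma}\label{lem:promise}
With probability at least $1-e^{-30N}$, the planted pair is a $1$-input and the
resampled pair is a $0$-input.
\end{lemma}

\begin{proof}
The singular values of a Gaussian matrix with $n$ rows and at most $N$ columns
lie within $\sqrt N+t$ of $\sqrt n$, except with probability $2e^{-t^2/2}$
\cite[Theorem II.13]{DS}. We take $t=9\sqrt N$, so that they lie in
$[0.99\sqrt n,1.01\sqrt n]$, and apply this to a bounded number of matrices.
Rounding changes norms by $O(1/N)$.

Each of $X,Y,G,H,G',H'$ is Gaussian, so no input is replaced by zero. Since
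$G-H$ is Gaussian and $X\psi=Y\psi$, we get $|(A-B)\psi|\le1.01+o(1)$.

Given $(x,y)$, each coordinate of $z$ has variance $1/3$. The coordinates of
$x'-y'$ are therefore independent centred normals of variance
$(2/3+2)/2=4/3$. So $G'-H'$ is a Gaussian matrix stretched by $\sqrt{4/3}$ in
the direction $\psi$. Also, $X-Y$ is $\sqrt2$ times a Gaussian matrix on
$\psi^\perp$. For a unit vector $v=v_1\psi+v^\perp$ we obtain
\[
|(A'-B')v|^2\ge0.99^2\left(\tfrac43v_1^2+3|v^\perp|^2\right)-o(1)>1.1^2.
\qedhere
\]
\end{proof}

\subsection{A normal form for protocols}

\begin{fact}[Coudron and Harrow {\cite[Theorem 1]{CH}}]\label{fact:CH}
If a partial function has a bounded-error protocol with $Q\ge1$ qubits of
communication and an arbitrary shared state, then it has one with $O(Q)$ qubits
of communication and a maximally entangled shared state.
\end{fact}

At the cost of another constant factor, the players pass a single qubit $M$
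back and forth. The protocols in Theorem~\ref{thm:rare} have the following
form. The initial state $\varphi_0$ is a maximally entangled state together
with zero ancillas, and
\[
\varphi_t=U_t\varphi_{t-1}\quad(1\le t\le c),\qquad p=\|\Pi\varphi_c\|^2.
\]
For odd $t$, the unitary $U_t$ depends on Alice's input and acts on her memory
and $M$. For even $t$, it depends on Bob's input and acts on his memory and
$M$. The projection $\Pi$ acts on $M$ alone.

\subsection{Theorem \ref{thm:rare} implies Theorem \ref{thm:main} and
Corollary \ref{cor:lsd}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the upper bound, Alice chooses an orthogonal $4n\times4n$ matrix $O_A$ with
the contraction $A/2$ in its top left corner, and Bob chooses $O_B$ similarly.
Given a proof $v\in\C^N\subset\C^{4n}$, Alice sends
$(|0\rangle O_Av+|1\rangle v)/\sqrt2$. Bob applies $O_B$ controlled on the
first qubit. He then measures the projection onto
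$(|0\rangle-|1\rangle)\otimes\C^{2n}$, which succeeds with probability
$|(A-B)v|^2/16$. They repeat this a constant number of times in parallel, and
accept if the frequency of success is below $1.075^2/16$. The acceptance
operator is diagonal in a product basis of singular vectors of $A-B$, so
entangled proofs do not help. The error can thus be made at most $10^{-3}$.

For the lower bound, suppose that $\QCMA^*(\SV_N)\le\delta c$ for a small
absolute constant $\delta$. By Lemma~\ref{lem:promise}, some fixed proof is
accepted with probability at least $2/3$ on a set of $1$-inputs of planted
measure at least $2^{-c-1}$. Apply Fact~\ref{fact:CH} to the problem of
separating this set from the $0$-inputs, and pass to the normal form. The
resulting protocol contradicts Theorem~\ref{thm:rare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lsd}]
In the repeated protocol above, Alice applies a real isometry and Bob measures
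a real projection, in dimension $N^{O(1)}$. Let $\vartheta$ be the least angle
between their ranges. The maximal acceptance probability is $\cos^2\vartheta$,
and the distance between the unit spheres is $\sqrt{2-2\cos\vartheta}$. So the
two ranges form an instance of $\mathrm{LSD}$ with the same answer. Padding
handles the remaining dimensions.
\end{proof}

\section{Bounded states and their information}\label{sec:bounded}

In this section we isolate the property of protocols that we need, and state
our information bound. Put
\[
\ell=N^{1/8}\log^3N,\qquad R=e^{\ell/2},\qquad
\Omega_r=r^{-1/2}\sum_{i=1}^r|i\rangle|i\rangle.
\]

\begin{definition}[Bounded states]
Let $\Psi$ assign to each pair of inputs a vector of norm at most $1$ in a
finite-dimensional space $\cK_A\otimes\cK_B$. We call $\Psi$
\emph{$R_0$-bounded} if, for some $r$,
\[
\Psi(A,B)=\big(a(A)\otimes b(B)\big)\Omega_r,\qquad
\|a(A)\|^2,\ \|b(B)\|^2\le R_0,
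\]
where $a(A)\colon\C^r\to\cK_A$ and $b(B)\colon\C^r\to\cK_B$ are linear. The
\emph{mass} of $\Psi$ is $\E\|\Psi(A,B)\|^2$, taken over the planted pair.
\end{definition}

\begin{lemma}\label{lem:YK}
The states $\varphi_t$ and $\Pi\varphi_c$ are $4^c$-bounded, whichever player
holds $M$. The tensor product of an $R_1$-bounded state and an $R_2$-bounded
state is $R_1R_2$-bounded.
\end{lemma}

\begin{proof}
Following Yao \cite{Yao} and Kremer \cite{Kremer}, expand $M$ in the standard
basis after each step. This writes the state as
$\sum_{i\in\{0,1\}^t}(a_i(A)\otimes b_i(B))\Omega_d$ with contractions
$a_i,b_i$. Take $r=2^td$, and let $a$ and $b$ be $2^{t/4}$ times the block rows
$(a_i)_i$ and $(b_i)_i$. The second assertion is immediate.
\end{proof}

\paragraph{Holevo information.}
For $\rho\ge0$ of finite rank, let $\Ent(\rho)=-\tr\rho\log(\rho/\tr\rho)$,
with $\Ent(0)=0$. For a family $\rho=(\rho_{u,x})$ of such operators, indexed
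by a pair of random variables, put
\[
\bar\rho_u=\E[\rho_{u,x}\mid u],\qquad
\chi(\rho)=\E\big[\Ent(\bar\rho_u)-\Ent(\rho_{u,x})\big].
\]
This is the Holevo information about $x$ given $u$, multiplied by the total
mass $\E\tr\rho$. It is non-negative, as $\Ent$ is concave. For fixed $u$, our
families will always be supported in a common finite-dimensional space.

\paragraph{The players' views.}
Let $\Psi$ be $R$-bounded. For fixed $\nu,x,y$, regard $\Psi(A,B)$ as a
function of $G^\perp$ and $H^\perp$. This gives a vector
\[
\Psi^{x,y}\in\big(L^2(G^\perp)\otimes\cK_A\big)\otimes
\big(\cK_B\otimes L^2(H^\perp)\big),
\]
where the $L^2$ spaces refer to the laws given $\nu$. We call the two factors
\emph{Alice's side} and \emph{Bob's side}. Let $u=(\nu,z,y)$, and let
$\rho_{u,x}$ be the marginal of $\Psi^{x,y}$ on Bob's side. Define
$\cI_B(\Psi)=\chi(\rho)$. Define $\cI_A(\Psi)$, Alice's information about $y$,
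symmetrically.

There is a convenient formula for $\rho$. Consider the $r\times r$ matrices
$P(A)=(a(A)^*a(A))^T$ and $Q(B)=b(B)^*b(B)/r$. For all pairs of inputs,
\begin{equation}\label{eq:PQ}
0\le P(A)\le R\,\Id,\qquad 0\le Q(B)\le (R/r)\,\Id,\qquad
\tr P(A)Q(B)=\|\Psi(A,B)\|^2\le1.
\end{equation}
Let $W=W_u$ map $v\in\C^r$ to the function $H^\perp\mapsto b(B)v/\sqrt r$,
which lies on Bob's side. Taking the partial trace gives
\begin{equation}\label{eq:rho}
\rho_{u,x}=W\,\E[P(A)\mid X,Z,\psi,x]\,W^*,\qquad W^*W=\E[Q(B)\mid u].
\end{equation}

\begin{theorem}\label{thm:info}
If $\Psi$ is $R$-bounded and has mass $m\ge e^{-5c}$, then
\[
\cI_A(\Psi),\ \cI_B(\Psi)\le Cmc\log N.
\]
\end{theorem}

The trivial bound is of order $m\ell$, and $\ell$ is larger than $c^5$. We
prove Theorem~\ref{thm:info} in Section~\ref{sec:info}.

\section{Cut and paste for bounded states}\label{sec:cut}

In this section we deduce Theorem~\ref{thm:rare} from Theorem~\ref{thm:info}.

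\subsection{A recovery lemma}

The next lemma is a version of the recovery theorems of \cite{Wilde,JRSWW}. We
need a Hilbert space estimate with a continuous parameter, so we give the
proof, which follows their interpolation method.

\begin{lemma}\label{lem:recovery}
Let $x$ have law $\mu$, and let $\Psi^x\in\mathcal A\otimes M\otimes\mathcal B$
be vectors of norm at most $1$, with $M$ and $\mathcal B$ finite-dimensional.
Let $\rho_x$ and $\rho'_x$ be their marginals on $\mathcal B$ and on
$M\otimes\mathcal B$, with means $\bar\rho$ and $\bar\rho'$. Let
$\Psi^\bullet\in L^2(\mu)\otimes\mathcal A\otimes M\otimes\mathcal B$ be the
function $x'\mapsto\Psi^{x'}$. Let $s\in\R$ be independent of $x$, with density
$\frac\pi2\cosh^{-2}(\pi s)$, and put
\[
w=\tfrac12+is,\qquad J=\rho_x^{\,w}\,\bar\rho^{\,-w},\qquad
J'=(\rho'_x)^{w}(\bar\rho')^{-w}.
\]
Then the following hold.
\begin{enumerate}
\item Almost surely, $J'\Psi^\bullet$ has marginal $\rho'_x$ on
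$M\otimes\mathcal B$. Moreover $\E_xJ'^*J'\le\Id$.
\item $\E_{x,s}\|(J'-J)\Psi^\bullet\|^2\le\chi(\rho')-\chi(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely, the supports of $\rho_x,\rho'_x$ lie in those of
$\bar\rho,\bar\rho'$. The marginal of $\Psi^\bullet$ on $M\otimes\mathcal B$ is
$\bar\rho'$. We have $J'\bar\rho'J'^*=\rho'_x$, and $\E_xJ'^*J'$ is the support
projection of $\bar\rho'$. This proves the first item. Similarly
$J\bar\rho J^*=\rho_x$, so both $J\Psi^\bullet$ and $J'\Psi^\bullet$ have
squared norm $\tr\rho_x$.

On the strip $0\le\operatorname{Re}w\le1/2$, consider the bounded continuous
function
\[
f(w)=\E_x\tr\big[(\rho'_x)^{1-w}\rho_x^{\,w}\,\bar\rho^{\,-w}(\bar\rho')^{w}\big],
\]
which is holomorphic in the interior. The support of $\rho'_x$ lies in that of
$\Id\otimes\rho_x$, so $f(0)=\E\tr\rho_x$. Put $g=f(0)-\operatorname{Re}f$. On
the imaginary axis $|f|\le f(0)$, so $g\ge0$ there. On the other boundary line
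$\bar w=1-w$, and so
\[
\E_x\|(J'-J)\Psi^\bullet\|^2=2g(\tfrac12+is).
\]
The right derivative of $f$ at $0$ is
\[
\E_x\tr\rho'_x\big(-\log\rho'_x+\log\rho_x-\log\bar\rho+\log\bar\rho'\big)
=\chi(\rho)-\chi(\rho').
\]
We may differentiate under the expectation because
$(\rho'_x)^{1/2}\log\rho'_x$ and $(\rho'_x)^{1/2}\log\rho_x$ are uniformly
bounded. (The squared Hilbert--Schmidt norm of the latter is
$\tr\rho_x\log^2\rho_x$.) Poisson's formula for the strip gives
\[
g(\eps)\ge\int_\R\frac{\sin2\pi\eps}{\cosh2\pi s+\cos2\pi\eps}\,
g(\tfrac12+is)\,ds.
\]
Divide by $\eps$ and let $\eps\downarrow0$. The kernel then tends to
$\pi\cosh^{-2}(\pi s)$, and Fatou's lemma yields the second item.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rare}}

Suppose that $\Pr[p(A,B)\ge2/3]\ge2^{-c-1}$. Put $k=8(c+1)$ and
$m=\E\,p(A,B)^k$. Since $\frac23\cdot2^{-1/8}>0.6$, we have
\begin{equation}\label{eq:mass}
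m\ge0.6^k\ge e^{-5c},\qquad \E\,p(A,B)^{k+1}\ge m^{1+1/k}\ge0.6\,m.
\end{equation}

\subsubsection*{Many copies of the protocol}

Let $K=\lceil c^3\log^2N\rceil$, and for $0\le t\le c$ define
\[
\Psi_t=(\Pi\varphi_c)^{\otimes k}\otimes
\bigotimes_{i=0}^c\varphi_i^{\otimes K}\otimes\varphi_t .
\]
We call the last factor the \emph{active copy}, and from now on $M$ denotes its
message qubit. All memories stay with their owners. The messages of the first
$k$ factors go to Alice. For each $i$, we give Bob $j_i$ of the $K$ messages in
$\varphi_i^{\otimes K}$ and give Alice the rest. The numbers
$j_i\in\{0,\dots,K\}$ will be chosen shortly.

Each $\Psi_t$ has mass $m$. It has $O(cK)$ factors, and $c^2K=o(\ell)$. By
Lemma~\ref{lem:YK} it is $R$-bounded, for every allocation of the messages. So
Theorem~\ref{thm:info} applies to it. In the rest of this section, a player's
side does not include $M$.

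\subsubsection*{Resampling one input}

Put $\omega=(\nu,x,y,z,\tilde z,s)$, with an independent $s$ as in
Lemma~\ref{lem:recovery}. For a vector $\Phi$ depending on $\omega$, write
$\|\Phi\|_*=(\E_\omega\|\Phi\|^2)^{1/2}$.

Fix $u=(\nu,z,y)$. Apply Lemma~\ref{lem:recovery} to $x\mapsto\Psi_t^{x,y}$,
with $\mu$ the law of $x$ given $z$. By \eqref{eq:rho}, we may take
$\mathcal B$ to be a finite-dimensional subspace of Bob's side. We obtain
operators $J_t,J'_t$ and a vector $\Psi_t^{\bullet,y}$, in which Alice's input
is $A'$. The vectors $\Psi_t^{x,y}$ and $J'_t\Psi_t^{\bullet,y}$ purify the same
operator on $M$ and Bob's side. Hence there is a unique partial isometry
$\alpha_t$, whose initial space is the support of Alice's marginal of
$\Psi_t^{x,y}$, such that
\begin{equation}\label{eq:alpha}
\alpha_t\Psi_t^{x,y}=J'_t\Psi_t^{\bullet,y}.
\end{equation}
It maps Alice's side to its tensor product with $L^2(x')$. Set
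$e_t=\|(J'_t-J_t)\Psi_t^{\bullet,y}\|_*$.

Exchanging the players, and using $\tilde z$ in place of $z$, we obtain partial
isometries $\beta_t$ on Bob's side and errors $\tilde e_t$.

\begin{claim}\label{cl:errors}
The $j_i$ can be chosen so that $\sum_{t=0}^c(e_t+\tilde e_t)=o(\sqrt m)$.
\end{claim}

\begin{proof}
Fix $t$ and all $j_i$ with $i\ne t$. The $K+1$ copies of $\varphi_t$ in
$\Psi_t$ are interchangeable. So $\cI_B(\Psi_t)$ depends only on the number $j$
of their messages held by Bob; call it $\cI(j)$. By Lemma~\ref{lem:recovery},
$e_t^2\le\cI(j_t+1)-\cI(j_t)$. The average of this over $j_t$ telescopes, and
by Theorem~\ref{thm:info} it is at most $Cmc\log N/K$. The same holds for
$\tilde e_t^{\,2}$. Choosing the $j_i$ independently and uniformly, we see that
some choice gives
\[
\sum_t(e_t+\tilde e_t)\le2(c+1)\sqrt{Cmc\log N/K}=O\big(\sqrt{m/\log N}\big).
\qedhere
\]
\end{proof}

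\subsubsection*{Resampling both inputs}

Define
\[
\Phi_t=(\alpha_t\otimes\Id_M\otimes\beta_t)\Psi_t^{x,y}.
\]
Given $\omega$, this is a vector-valued function of the independent variables
$\xi_A=(x',G^\perp)$ and $\xi_B=(y',H^\perp)$, which determine $A'$ and $B'$.
Let $U'_t$ be the operator that applies the $t$th step of the protocol, on the
inputs $(A',B')$, to the active copy.

\begin{claim}\label{cl:hybrid}
We have $\|\Phi_c-U'_c\cdots U'_1\Phi_0\|_*=o(\sqrt m)$.
\end{claim}

\begin{proof}
First let $t$ be even. With $y$ fixed, Bob's step is a unitary $U_t$ on $M$ and
his side, and it does not depend on Alice's input. Hence
$J'_t=U_tJ'_{t-1}U_t^*$. So both $\Psi_t^{x,y}$ and $J'_t\Psi_t^{\bullet,y}$
are obtained from their predecessors by applying $U_t$, and therefore
$\alpha_t=\alpha_{t-1}$. By symmetry, $\beta_t=\beta_{t-1}$ for odd $t$.

Now let $t$ be odd. Alice's step does not change the marginals on Bob's side,
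so $J_t=J_{t-1}$. This operator commutes with $U'_t$, and thus
\[
J_t\Psi_t^{\bullet,y}=U'_tJ_{t-1}\Psi_{t-1}^{\bullet,y}.
\]
The contraction $\beta_t=\beta_{t-1}$ also commutes with $U'_t$. By
\eqref{eq:alpha},
\[
\|\Phi_t-U'_t\Phi_{t-1}\|_*
\le\|J'_t\Psi_t^{\bullet,y}-U'_tJ'_{t-1}\Psi_{t-1}^{\bullet,y}\|_*
\le e_t+e_{t-1}.
\]
For even $t$ we similarly get the bound $\tilde e_t+\tilde e_{t-1}$. Sum over
$t$ and use Claim~\ref{cl:errors}.
\end{proof}

Let $h=h(\omega,\xi_A,\xi_B)=\|\Phi_0(\xi_A,\xi_B)\|^2$. Then
$\E[h\mid\omega]=\|\Psi_0^{x,y}\|^2\le1$ and $\E h=m$. We must check that this
weight does not concentrate on the exceptional event $\mathcal E$ that
$(A',B')$ is not a $0$-input.

\begin{claim}\label{cl:dense}
We have $\E[h1_{\mathcal E}]=o(m)$.
\end{claim}

\begin{proof}
Take $W$ and $P$ as in \eqref{eq:rho}, for the state $\Psi_0$ with $M$ held by
Bob. For fixed $\xi_A$, the marginal of $\Psi_0^{\bullet,y}(\xi_A)$ on $M$ and
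Bob's side is $WP(A')W^*\le RWW^*$. Write $\beta_0(\xi_B)$ for the finite-rank
map $\beta_0$ followed by evaluation at $\xi_B$. Since
$\Phi_0=\beta_0J'_0\Psi_0^{\bullet,y}$, we have
\[
h\le h_B(\omega,\xi_B):=R\,\|\beta_0(\xi_B)J'_0W\|_2^2 .
\]
Average over $\xi_B$, and then over $x$ using the first item of
Lemma~\ref{lem:recovery}. This gives $\E h_B\le R\,\E\|W\|_2^2\le R^2$. By
symmetry, $h\le h_A(\omega,\xi_A)$ for some $h_A$ with $\E h_A\le R^2$. Put
$\bar h_A=\E[h_A\mid\omega]$, so that $\E[h\mid\omega,\xi_B]\le\bar h_A$.

We split $\E[h1_{\mathcal E}]$ into three parts. The event $\bar h_A>e^N$
depends only on $\omega$, so it contributes at most its probability, which is
at most $R^2e^{-N}$. The event that $\bar h_A\le e^N$ and $h_B>e^{2N}$
contributes at most $e^N\Pr[h_B>e^{2N}]\le R^2e^{-N}$. Elsewhere
$h\le e^{2N}$. By Lemma~\ref{lem:promise},
\[
\E[h1_{\mathcal E}]\le2e^{\ell-N}+e^{-28N}=o(m).\qedhere
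\]
\end{proof}

\subsubsection*{Finishing the proof}

The maps $\alpha_c,\beta_c$ are isometric on the supports of the two marginals,
and they do not act on $M$. So \eqref{eq:mass} gives
\[
\|\Pi\Phi_c\|_*^2=\|\Pi\Psi_c^{x,y}\|_*^2=\E\,p(A,B)^{k+1}\ge0.6\,m.
\]
At time $0$, the active copy is a tensor factor that does not depend on the
inputs. Thus $J'_0$, $\alpha_0$ and $\beta_0$ act on it only by support
projections, which fix $\varphi_0$. Hence $\Phi_0=\Phi\otimes\varphi_0$ for
some $\Phi$. By Claim~\ref{cl:dense} and the hypothesis on $0$-inputs,
\[
\|\Pi U'_c\cdots U'_1\Phi_0\|_*^2=\E[h\cdot p(A',B')]\le m/3+o(m).
\]
These two estimates contradict Claim~\ref{cl:hybrid}.\qed

\section{A sampling theorem for flat matrices}\label{sec:sampling}

In this section $\ell\ge2$ may be arbitrary.

\begin{definition}[Flat matrices]
An $r\times r$ matrix $F\ge0$ is \emph{$\ell$-flat} if $\tr F\le1$ and
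$\|F\|\le e^\ell/r$.
\end{definition}

For a matrix-valued function $f$ on Gaussian space, let $f^{=d}$ be its Hermite
component of degree $d$. Write $f^{\le L}=\sum_{d\le L}f^{=d}$ and
$f^{>L}=f-f^{\le L}$. The Ornstein--Uhlenbeck operator is
$T_wf=\sum_dw^df^{=d}$.

\begin{theorem}\label{thm:sampling}
Let $\Gamma$ be a Gaussian matrix with $D$ columns, and let $F(\Gamma)$ be a
measurable function with $\ell$-flat values. Let $v$ be uniform on the unit
sphere of $\R^D$, and put $F_v(g)=\E[F(\Gamma)\mid\Gamma v=g]$. Then for every
integer $L\ge1$,
\[
\E_{v,g}\|F_v^{>L}(g)\|_1\le\big(C\ell^{5/4}L^{1/2}D^{-1/4}\big)^L,
\]
where $g$ is a standard Gaussian vector.
\end{theorem}

The bound depends neither on $r$ nor on the number of rows of $\Gamma$. For the
proof, put $q=1+1/\ell$ and
\[
\tn f=r^{1-1/q}\big(\E\|f\|_q^2\big)^{1/2}.
\]
By H\"older's inequality $\E\|f\|_1\le\tn f$. If $F$ has $\ell$-flat values,
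then $\tn F\le e$.

\subsection{Two level-$d$ inequalities}

Let $F=\sum_{S\subseteq[D]}F_S$ be the Efron--Stein decomposition with respect
to the columns. That is,
$F_S=\prod_{i\in S}(\Id-\E_i)\prod_{i\notin S}\E_i\,F$, where $\E_i$ averages
over the $i$th column. The next lemma is proved as in \cite{BRW}; see also
Ricard and Xu \cite{RX}.

\begin{lemma}\label{lem:ES}
We have $\sum_S\ell^{-|S|}\tn{F_S}^2\le\tn F^2$. In particular, if $F$ has
$\ell$-flat values, then $\sum_{|S|=d}\tn{F_S}\le e(\ell D)^{d/2}$.
\end{lemma}

\begin{proof}
Ball, Carlen and Lieb \cite{BCL} proved that for $1\le q\le2$ and all matrices
$U,V$,
\[
\tfrac12\big(\|U+V\|_q^2+\|U-V\|_q^2\big)\ge\|U\|_q^2+(q-1)\|V\|_q^2.
\]
So $t\mapsto\|U+tV\|_q^2-(q-1)t^2\|V\|_q^2$ is convex. It follows that
$\|U+V\|_q^2\ge\|U\|_q^2+\lambda_U(V)+(q-1)\|V\|_q^2$, where the real-linear
functional $\lambda_U$ is a subgradient of $\|\cdot\|_q^2$ at $U$. Take
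$U=\E_if$ and $V=f-\E_if$, and average. This gives
\[
\tn f^2\ge\tn{\E_if}^2+\ell^{-1}\tn{f-\E_if}^2.
\]
Applying this for $i=1,\dots,D$ in turn proves the first assertion. The second
follows by Cauchy--Schwarz.
\end{proof}

For Hermite levels we use interpolation, as in Pisier's work on holomorphic
semigroups \cite{Pisier}. We shall twice need the conformal map
\begin{equation}\label{eq:conformal}
w(\zeta)=i\tan(\pi\zeta/4)
\end{equation}
from the strip $0<\operatorname{Re}\zeta<1$ onto the upper half of the unit
disc. It sends the line $\operatorname{Re}\zeta=0$ to $(-1,1)$ and the line
$\operatorname{Re}\zeta=1$ to the semicircle. It satisfies
$\operatorname{Re}\zeta\le\frac4\pi\arctan|w(\zeta)|$.

\begin{lemma}\label{lem:OU}
We have $\tn{f^{=d}}\le\ell^d\tn f$ for all $d$. Consequently, for
$0\le\sigma\le1$ and $L\ge1$,
\[
\tn{(T_\sigma f)^{>L}}\le3(2\sigma\ell)^L\tn f.
\]
\end{lemma}

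\begin{proof}
For real $w\in[-1,1]$ the operator $T_w$ is an average, so it is a contraction
on $L^2(S_{q_0})$ for every $q_0\ge1$. For $|w|=1$ it is a contraction on the
Hilbert space $L^2(S_2)$. Suppose that $w=w(\zeta)$ has $|w|\le1/\ell$. Then
$\vartheta=\operatorname{Re}\zeta\le4/(\pi\ell)\le2(1-1/q)$, so
$1/q=(1-\vartheta)/q_0+\vartheta/2$ for some $q_0\in[1,2]$. By Stein's
interpolation theorem, $T_w$ is a contraction on $L^2(S_q)$. As $T_{-1}$ is an
isometry, this holds on the whole disc $|w|\le1/\ell$. Cauchy's estimate gives
the first assertion.

If $\sigma\ell\le1/2$, sum this bound over $d>L$. Otherwise, subtract the terms
with $d\le L$ from $T_\sigma f$, and use
$1+\sum_{d\le L}(\sigma\ell)^d\le3(2\sigma\ell)^L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sampling}}

Let $b=\lfloor\sqrt{D/\ell}/e\rfloor$. If $b=0$, the theorem follows from
Lemma~\ref{lem:OU} with $\sigma=1$. So assume that $b\ge1$.

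We may generate $v$ as $O1_I/\sqrt b$, where $O$ is a Haar orthogonal matrix
and $I$ is a uniform $b$-element subset of $[D]$. Fix $O$ and replace $F$ by
$\Gamma\mapsto F(\Gamma O^T)$. It now suffices to treat $v=1_I/\sqrt b$.

For non-empty $S$, put $g_S=\Gamma1_S/\sqrt{|S|}$ and $f_S=\E[F_S\mid g_S]$, so
that $\tn{f_S}\le\tn{F_S}$. If $S\not\subseteq I$, then $\E[F_S\mid g_I]=0$. If
$S\subseteq I$, then $g_I$ is $\sqrt{|S|/b}\,g_S$ plus Gaussian noise that is
independent of the columns in $S$. Therefore
\[
F_v=\E F+\sum_{\emptyset\ne S\subseteq I}T_{\sqrt{|S|/b}}\,f_S.
\]
A set of size $d$ lies in $I$ with probability at most $(b/D)^d$. By
Lemmas~\ref{lem:ES} and \ref{lem:OU},
\[
\E_I\tn{F_v^{>L}}
\le\sum_{d\ge1}3\big(2\ell\sqrt{d/b}\big)^L\Big(\frac bD\Big)^de(\ell D)^{d/2}
\le3e\Big(\frac{2\ell}{\sqrt b}\Big)^L\sum_{d\ge1}d^{L/2}e^{-d}.
\]
The last sum is at most $2L^{L/2}$, and $b\ge\sqrt{D/\ell}/(2e)$.\qed

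\subsection{Low degree implies domination}

\begin{lemma}\label{lem:dom}
For all $d$ and $L$ there is a radial function $\kappa\ge0$ on Gaussian space
$\R^d$, with $(\E\kappa)^2\le(d+1)^L$, such that the following holds. Every
bounded function $f$ with positive semidefinite values satisfies
\[
f(g)\le\kappa(g)\,\E[\kappa f]+|f^{>L}(g)|.
\]
\end{lemma}

\begin{proof}
Let $k(g,g')$ be the kernel of the projection onto polynomials of degree at
most $L$, and let $\kappa(g)=k(g,g)^{1/2}$. Then $\kappa$ is radial,
$\E\kappa^2=\binom{d+L}{L}\le(d+1)^L$, and
$k(g,g')\le\kappa(g)\kappa(g')$. Since $f\ge0$, we get
$f^{\le L}(g)=\E_{g'}[k(g,g')f(g')]\le\kappa(g)\,\E[\kappa f]$.
\end{proof}

\section{Bounded states carry little information: Proof of Theorem
\ref{thm:info}}\label{sec:info}

By symmetry it is enough to bound $\cI_B(\Psi)$. We keep the notation of
\eqref{eq:PQ} and \eqref{eq:rho}, and set
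\[
\bar P=\E[P(A)\mid X,Z],\qquad
\tau=\bar P^{1/2}\,\E[Q(B)\mid X,Z,\psi]\,\bar P^{1/2},\qquad
\bar\tau=\E[\tau\mid X,Z].
\]
Note that $\psi$ is independent of $(X,Z,G)$. One may think of $\tau$ as
Alice's state, given $X$, $Z$ and $\psi$, when she holds $G$ in superposition.

\subsection{Alice learns little about the hidden direction}

\begin{lemma}\label{lem:hidden}
Let $\lambda=(N+1)^c$. There is $E_1=E_1(X,Z,\psi)\ge0$ such that
\[
\tau\le\lambda\bar\tau+E_1,\qquad \E\tr E_1\le N^{-c/60}.
\]
\end{lemma}

\begin{proof}
Write $\psi=g/|g|$, with $g$ a standard Gaussian vector in $\R^N$. Complete
$v_1=\psi$ to a uniformly random orthonormal basis $v_1,\dots,v_N$. For
$\theta\in[0,1]$, let $I\subseteq[N]$ contain $1$, and contain each other index
independently with probability $\theta$. Let $Y_\theta v_i=Xv_i$ for $i\in I$,
and let the other $Y_\theta v_i$ be fresh Gaussian vectors. Define
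\[
\mathcal Q(Y)=\E_H[Q([Y,H])\mid Z],\qquad
\tau_\theta=\bar P^{1/2}\,\E[\mathcal Q(Y_\theta)\mid X,Z,g]\,\bar P^{1/2}.
\]
Then $\tau_\theta$ is a polynomial in $\theta$, and $\tau_0=\tau$. We study
$\tau_\theta^{>c}$, the Hermite tail in the variable $g$, in the Banach space
with norm $\E_{X,Z,g}\|\cdot\|_1$.

\paragraph{Complex $\theta$.}
Fix $Z$ and the basis, and take the Efron--Stein decomposition of $\mathcal Q$
with respect to the variables $Yv_i$. Then
\[
\E[\mathcal Q(Y_\theta)\mid X]=\sum_S\theta^{|S\setminus\{1\}|}\mathcal Q_S(X).
\]
By orthogonality and \eqref{eq:PQ}, for complex $|\theta|\le1$ this has norm at
most $R/\sqrt r$ in $L^2(S_2)$. Averaging over the basis and taking a Hermite
tail do not increase that norm. As $\|\bar P\|\le R$ and
$\|\cdot\|_1\le\sqrt r\|\cdot\|_2$, we obtain
\begin{equation}\label{eq:disc}
\E\|\tau_\theta^{>c}\|_1\le R^2=e^\ell\qquad(|\theta|\le1).
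\end{equation}

\paragraph{Real $\theta$ that is not too small.}
Fix $X$ and $Z$, and condition on $|I|=D$. For an $N\times D$ matrix $\Gamma$,
let $F(\Gamma)$ be the mean of $\bar P^{1/2}\mathcal Q(Y)\bar P^{1/2}$, where
$Y$ agrees with $X$ on the range of $\Gamma$ and is a fresh Gaussian matrix on
its orthogonal complement. By \eqref{eq:PQ}, the values of $F$ are $\ell$-flat.
For any unit vector $v$, the range of a Gaussian $\Gamma$ conditioned on
$\Gamma v=g$ is a uniformly random $D$-dimensional subspace containing $g$. So
is the span of the $v_i$ with $i\in I$. Hence the conditional version of
$\tau_\theta$ equals $F_v(g)$ for every $v$, and Theorem~\ref{thm:sampling}
applies to it with $L=c$.

Let $\theta_0=N^{-1/4}$ and $\theta\in[\theta_0,1]$. By Chernoff's bound,
$D\ge N^{3/4}/2$ except with probability $\exp(-N^{3/4}/8)$. For such $D$,
\[
C\ell^{5/4}c^{1/2}D^{-1/4}\le N^{5/32+1/80-3/16+o(1)}=N^{-3/160+o(1)},
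\]
and for the remaining $D$ the left side is at most $N$. Therefore
\begin{equation}\label{eq:segment}
\E\|\tau_\theta^{>c}\|_1\le N^{-c/55}\qquad(\theta_0\le\theta\le1).
\end{equation}

\paragraph{Extrapolating to $\theta=0$.}
With $w=w(\zeta)$ as in \eqref{eq:conformal}, put
$\theta(\zeta)=(w^2+\theta_0)/(1+\theta_0w^2)$. This maps the closed strip into
the closed unit disc, and the line $\operatorname{Re}\zeta=0$ into
$[\theta_0,1]$. It vanishes at
$\zeta_0=\frac4\pi\arctan\sqrt{\theta_0}\le2N^{-1/8}$. The three lines theorem,
with \eqref{eq:disc} and \eqref{eq:segment}, gives
\[
\E\|\tau^{>c}\|_1\le N^{-(1-\zeta_0)c/55}\,e^{\ell\zeta_0}\le N^{-c/60},
\]
since $\ell\zeta_0\le2\log^3N$.

Finally, apply Lemma~\ref{lem:dom} with $d=N$ and $L=c$. As $\kappa$ is radial
and $\tau$ depends only on the direction of $g$, we have
$\E_g[\kappa\tau]=(\E\kappa)\bar\tau$. Averaging the resulting inequality over
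$|g|$ proves the lemma.
\end{proof}

\subsection{Bob's view is almost dominated}

\begin{lemma}\label{lem:bob}
There are scalars $\kappa_{u,x}\ge0$ and operators $\sigma_u\ge0$, supported in
the range of $W_u$, such that $\sigma_{u,x}=\kappa_{u,x}\sigma_u$ satisfies
\[
\E\tr\sigma_{u,x}\le N^{22c},\qquad
\E\tr(\rho_{u,x}-\sigma_{u,x})_+\le3N^{-c/60}.
\]
\end{lemma}

\begin{proof}
Write $\E'$ for expectation given $(X,Z,\psi)$. Under this conditioning, $x$ is
independent of $(Y,y)$, and hence of $W$. Put
\[
V=W\bar P^{1/2},\qquad \hat P=\bar P^{-1/2}P(A)\bar P^{-1/2},\qquad
\hat P_x=\E'[\hat P\mid x].
\]
Almost surely $P(A)$ is supported in the range of $\bar P$. So
$\rho_{u,x}=V\hat P_xV^*$, while $\E'V^*V=\tau$ and $\E'\hat P_x\le\Id$.

Let $\Delta=\lambda\bar\tau+E_1$, so that $\Delta\ge\tau$ by
Lemma~\ref{lem:hidden}. Then $V$ almost surely vanishes on the kernel of
$\Delta$, and so
\[
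V=\sqrt\lambda\,V_1\bar\tau^{1/2}+V_2,\qquad\text{where}\quad
V_1=\sqrt\lambda\,V\Delta^{-1}\bar\tau^{1/2},\quad V_2=V\Delta^{-1}E_1.
\]
Since $\Delta^{-1}\tau\Delta^{-1}\le\Delta^{-1}$, we have
\begin{equation}\label{eq:V}
\E'V_1^*V_1\le\lambda\bar\tau^{1/2}\Delta^{-1}\bar\tau^{1/2}\le\Id,\qquad
\E'V_2^*V_2\le E_1\Delta^{-1}E_1\le E_1.
\end{equation}
With $F=\bar\tau^{1/2}\hat P\bar\tau^{1/2}$, the decomposition of $V$ gives
\begin{equation}\label{eq:split}
\rho_{u,x}\le2\lambda V_1\,\E'[F\mid x]\,V_1^*+2V_2\hat P_xV_2^*.
\end{equation}
By \eqref{eq:V}, the last term has expected trace at most $2N^{-c/60}$.

What we have gained is that $F$ does not depend on $\psi$. Its non-zero
eigenvalues are those of $P(A)^{1/2}\,\E[Q(B)\mid X,Z]\,P(A)^{1/2}$, so it is
$\ell$-flat by \eqref{eq:PQ}. For fixed $X$ and $Z$, regard $F$ as a function
of the Gaussian matrix $Z_A$. Then $\E'[F\mid x]=F_\psi(g)$, where now
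$g=Z_A\psi=\sqrt2x-z$. Apply Theorem~\ref{thm:sampling} with $D=N$ and $L=20c$,
and then Lemma~\ref{lem:dom} with $d=n$. We get
\[
\E'[F\mid x]\le\kappa(g)\Sigma+E_2,
\]
where $\Sigma\ge0$ depends only on $(X,Z,\psi)$, the matrix $E_2\ge0$ depends
also on $x$, and
\[
\E[\kappa\tr\Sigma]\le(n+1)^{20c},\qquad
\E\tr E_2\le N^{(5/32+1/80-1/4+o(1))20c}\le N^{-3c/2}.
\]
Take $\kappa_{u,x}=\kappa(g)$ and $\sigma_u=2\lambda V_1\Sigma V_1^*$. By
\eqref{eq:V}, we have $\E\tr\sigma_{u,x}\le2\lambda(n+1)^{20c}\le N^{22c}$. By
\eqref{eq:V} and \eqref{eq:split}, the difference $\rho_{u,x}-\sigma_{u,x}$ is
bounded above by a positive semidefinite operator of expected trace at most
$2\lambda N^{-3c/2}+2N^{-c/60}\le3N^{-c/60}$.
\end{proof}

\subsection{From domination to information}

Put $\eta(s,t)=s\log(e(s+t)/s)$, which is jointly concave. The standard bounds
on the entropy of a mixture of two states give
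\[
0\le\Ent(\gamma+\delta)-\Ent(\gamma)-\Ent(\delta)\le\eta(\tr\gamma,\tr\delta)
\]
for operators $\gamma,\delta\ge0$. By Jensen's inequality, any two families
therefore satisfy
\begin{equation}\label{eq:additive}
|\chi(\gamma+\delta)-\chi(\gamma)-\chi(\delta)|
\le\eta(\E\tr\gamma,\E\tr\delta).
\end{equation}

Let $\sigma$ be as in Lemma~\ref{lem:bob}. Since $\Ent$ is homogeneous,
$\chi(\sigma)=0$. Put $E=(\rho-\sigma)_+$ and $\eps=\E\tr E\le3N^{-c/60}$. The
family
\[
\rho+(\sigma-\rho)_+=E+\sigma
\]
has total mass at most $\Lambda=N^{23c}$. Applying \eqref{eq:additive} to each
side, and using $\chi\ge0$, we obtain
\begin{equation}\label{eq:final}
\chi(\rho)\le\chi(E)+m\log\frac{e\Lambda}{m}+\eps\log\frac{e\Lambda}{\eps}.
\end{equation}

It remains to bound $\chi(E)$. For fixed $u$, the operators $E_{u,x}$ are
supported in the range of $W_u$, which has dimension at most $r$. Hence
$\Ent(\bar E_u)\le\tr\bar E_u\cdot\log r$. By \eqref{eq:PQ} and \eqref{eq:rho},
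we also have $\|E_{u,x}\|\le\|\rho_{u,x}\|\le e^\ell/r$, and so
$\Ent(E_{u,x})\ge\tr E_{u,x}\cdot\log(re^{-\ell}\tr E_{u,x})$. Jensen's
inequality now gives $\chi(E)\le\eps\log(e^\ell/\eps)$.

Since $\eps\le3N^{-c/60}$ and $m\ge e^{-5c}$, the first and last terms on the
right of \eqref{eq:final} are $o(m)$. The middle term is $O(mc\log N)$. This
proves Theorem~\ref{thm:info}.\qed

\end{document}
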